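# Almost exact factorizations of finite groups and Rohrbach's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any finite group, and let $x_1,\dots,x_h\ge1$ be real numbers with product $|G|$. We prove that $G=A_1\cdots A_h$ for subsets with $|A_i|\le 500x_i$. This solves Rohrbach's 1937 problem on thin bases of finite groups for every order $h$. We then prove the sharp asymptotic form: for fixed $h$, one can take $|A_i|\le(1+o(1))x_i$ as $\min x_i\to\infty$, uniformly in $G$. Thus every finite group has a factorization with any prescribed large sizes in which almost every element is represented exactly once. The proofs use the classification of finite simple groups.

## 1. Introduction

Shwartz, Adin and Roichman [SAR] call $(a_1,\dots,a_r)$ a *basis* of a finite group if every element is uniquely of the form $a_1^{k_1}\cdots a_r^{k_r}$ with $0\le k_i<m_i$. They show that the reflection group $G(r,p,n)$ is an exact product of cyclic subgroups whose orders are its degrees when $\gcd(n,p,r/p)=1$. They also show that this fails for $G(p^2,p,p)$.

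Behind this lies a general question. *Given a finite group $G$ and sizes $x_1,\dots,x_h$ with product $|G|$, how nearly can one achieve $G=A_1\cdots A_h$ with $|A_i|=x_i$?*

The exact version, for integer sizes, is Hooshmand's Problem 19.35 in the Kourovka Notebook. It has a negative answer (Bergman [Be]; see also [Mc]).

The approximate version goes back to Rohrbach [Ro]. Let $r_h(G)$ be the least size of a subset $A$ with $A^h=G$. Clearly $r_h(G)\ge|G|^{1/h}$. Rohrbach's problem (see [Na]) asks whether
$$r_h(G)\le c(h)\,|G|^{1/h}$$
for all finite groups. The best previous results known to me are the following.

* **All groups, all $h$.** Nathanson [Na] proved $r_h(G)=O_h\big((|G|\log|G|)^{1/h}\big)$. Chen [Ch] obtained the leading constant $h(1-1/h)^{1/h}$.
* **All groups, $h=2$.** Finkelstein, Kleitman and Leighton [FKL] and Kozma and Lev [KL1] solved this case using the classification. The bound of [KL1] is $r_2(G)\le\frac4{\sqrt3}|G|^{1/2}$. Larsen and Tiep [LT, §5] give $G=A_1A_2$ with $|A_1|\le x_1$ and $|A_2|\le2x_2$.
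* **Special groups, all $h$.** Jia [Ji] treated nilpotent groups. Kozma and Lev [KL2] treated groups whose composition factors are cyclic or alternating, with $|A_1|\le x_1$ and $|A_i|\le2x_i$ for $i>1$.

We prove two theorems for arbitrary finite groups.

**Theorem A.** *Let $G$ be a finite group, and let $x_1,\dots,x_h\ge1$ be real numbers with product $|G|$. Then $G=A_1\cdots A_h$ for some subsets with $|A_i|\le500x_i$.*

**Theorem B.** *For every $h$ and every $\varepsilon>0$ there is $x_0$ with the following property. If $G$ is a finite group and $x_1,\dots,x_h\ge x_0$ are real numbers with product $|G|$, then $G=A_1\cdots A_h$ for some subsets with $|A_i|\le(1+\varepsilon)x_i$.*

In Theorem B, at most $((1+\varepsilon)^h-1)|G|$ elements have more than one representation. So the factorization problem has a positive answer asymptotically. By counting, the limiting constant $1$ is optimal.

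Taking $x_i=|G|^{1/h}$ and $A=\bigcup A_i$ solves Rohrbach's problem.

**Corollary C.** *For every finite group $G$ and every $h$,*
$$r_h(G)\le500\,h\,|G|^{1/h}.$$
*For fixed $h$, one has $r_h(G)\le(h+o(1))|G|^{1/h}$ as $|G|\to\infty$.*

The linear dependence on $h$ is optimal. Indeed, for abelian $G$ we have $\binom{r_h(G)+h-1}{h}\ge|G|$, which forces $c(h)\ge(h!)^{1/h}>h/e$. Even for $h=2$, the corollary improves the constant $4/\sqrt3$ to $2+o(1)$.

Our tool is a covering version of the bases of [SAR]. We do not prove that every finite group has an exact basis. That would imply the minimal logarithmic signature conjecture (see [GKM]). Our proof also gives no explicit value of $x_0$.

Sections 2–4 prove Theorem A, and Sections 5–7 prove Theorem B.

## 2. Boxes and patches

Write $[m]_a=\{1,a,\dots,a^{m-1}\}$. A *box* is a product $[m_1]_{a_1}\cdots[m_r]_{a_r}$, and its *volume* is $m_1\cdots m_r$. The volume is attached to the expression and may exceed the cardinality. A basis of $G$ is the same thing as an expression of $G$ as a box of volume $|G|$.

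Suppose $G$ acts on a set $X$. A *patch* of volume $v$ is a set $B\xi$, where $B$ is a box of volume $v$ and $\xi\in X$. A set $Y\subseteq X$ is *exact* if it is a patch of volume $|Y|$.

The first lemma is the interval splitting used for cyclic groups in [KL2, LT].

**Lemma 2.1.** *Let $y_1,\dots,y_j\ge1$, and let $B$ be a box of volume $M\le y_1\cdots y_j$. Then $B\subseteq B_1\cdots B_j$ for some sets with $|B_1|\le y_1$ and $|B_i|\le2y_i$ for $i>1$.*

*Proof.* This is trivial if $M\le y_1$. Otherwise let $t$ be least with $m_1\cdots m_t>y_1$. Put
$$z=\frac{y_1}{m_1\cdots m_{t-1}},\qquad b=\lfloor z\rfloor,\qquad m=m_t,\qquad a=a_t.$$
Then $[m]_a\subseteq[b]_a\,[\lceil m/b\rceil]_{a^b}$. Since $m\ge b+1$,
$$\lceil m/b\rceil\le\frac{m+b-1}{b}\le\frac{2m}{b+1}\le\frac{2m}{z}.$$
Hence $B\subseteq B_1B'$, where $|B_1|\le y_1$ and $B'$ is a box of volume at most $2M/y_1$. Apply induction on $j$ to $B'$ and the numbers $2y_2,y_3,\dots,y_j$. ∎

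**Lemma 2.2.**

(a) *A box times a patch is a patch, and the volumes multiply. In particular, let $\pi:X\to Y$ be a $G$-map. Suppose that $Y_0\subseteq Y$ is covered by $a$ patches of volume at most $u$, and that each fibre is covered by $b$ patches of volume at most $v$. Then $\pi^{-1}(Y_0)$ is covered by $ab$ patches of volume at most $uv$.*

(b) *A solvable subgroup $R$ is a box of volume $|R|$. Every orbit of a $p$-subgroup is exact.*

(c) *For the action of $\mathrm{SL}_d(q)$ on projective space, every nonempty projective subspace is exact.*

*Proof.* (a) The first statement is clear. For the second, use $\pi^{-1}(B\eta)=B\pi^{-1}(\eta)$.

(b) If $K\lhd H$ has prime index $p$, then $H=[p]_aK$ for any $a\in H\setminus K$. A chain of such steps joins a solvable group to $1$, and joins a $p$-group to any of its subgroups.

(c) It suffices to treat the whole space, since the special linear group of a subspace embeds in $\mathrm{SL}_d(q)$. We use a Singer cycle, as is customary for logarithmic signatures [SSM].

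Identify the vector space with $\mathbb F_{q^d}$, and let $\theta$ generate its multiplicative group. Put $M=(q^d-1)/(q-1)$ and $e=\gcd(M,q-1)=\gcd(d,q-1)\le d$. Multiplication by $\theta^{q-1}$ is an element $\sigma$ of determinant $1$. It has $e$ orbits on points, each of length $M/e$, represented by $1,\theta,\dots,\theta^{e-1}$.

Let $g$ send $\theta^i$ to $\theta^{i+1}$ for $i<d-1$, and send $\theta^{d-1}$ to the scalar multiple of $\theta^d$ that makes $\det g=1$. Then $[M/e]_\sigma[e]_g\langle1\rangle$ is the whole projective space. ∎

## 3. Groups of Lie type

We recall standard facts from [Ca, Ta].

**Bruhat decomposition.** A finite group of Lie type in characteristic $p$ has a Weyl group $\mathcal W$, opposite Sylow $p$-subgroups $U,U^-$, and an abelian subgroup $T$ normalizing both. One has $|UTU^-|=|U|^2|T|$. We identify elements of $\mathcal W$ with representatives in $G$. Put
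$$U_w=U\cap wUw^{-1},\qquad U'_w=U\cap wU^-w^{-1}.$$
Then $|U|=|U_w||U_w'|$, and $U_w'$ contains a root subgroup if $w\ne1$. For a standard parabolic subgroup $P_J$,
$$G=\bigcup_{w\in\mathcal W}U_w\,w\,TU^-,\qquad G=\bigcup_{w\in\mathcal W/\mathcal W_J}U'_w\,w\,P_J.\tag{1}$$

**Classical groups.** A *classical group* means $\mathrm{SL}(V)$, $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$ or $\Omega(V)$, or a quotient of one of these by scalars. Here $V$ has dimension $n$ over $\mathbb F_q$, so $q$ is a square in the unitary case. Forms are nondegenerate, and $q$ is odd for orthogonal groups of odd dimension.

"Singular" means totally singular, or totally isotropic in the symplectic and unitary cases. In the linear case every subspace counts as singular. Let $m$ be the largest dimension of a singular subspace. We always assume $m\ge5$.

For $k<m$, the group $G$ is transitive on the set $X_k$ of singular $k$-subspaces. Outside the linear case, the following hold for a singular subspace $W$.

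* The stabilizer of $W$ has a subgroup acting as $\mathrm{SL}(W)$ on $W$ and dually on $V/W^\perp$.
* If $\dim W\le m-5$, the pointwise stabilizer of $W$ induces the classical group of the same type on $W^\perp/W$.
* The isometries acting trivially on $W$, $W^\perp/W$ and $V/W^\perp$ form a $p$-subgroup $Q_W$ of $G$. It acts regularly on the singular complements of $W^\perp$.

In the linear case, the pointwise stabilizer of $W$ induces $\mathrm{SL}(V/W)$.

Call a subspace $D$ *cosingular* if $D=W^\perp$ with $W$ singular. In the linear case every subspace counts as cosingular. In all cases the stabilizer of a cosingular subspace $D$ induces at least $\mathrm{SL}(V/D)$.

**Lemma 3.1.** *Let $D$ be cosingular and $E$ singular, with $E\cap D=0$. The set $F$ of singular complements of $D$ in $E+D$ is a regular orbit of a $p$-subgroup of $G$.*

*Proof.* In the linear case, use the maps $1+\varphi$, where $\varphi:V\to D$ vanishes on a fixed complement of $E$ containing $D$.

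Otherwise write $D=W^\perp$. Put $W_2=W\cap E^\perp$ and choose $W_1$ with $W=W_1\oplus W_2$. Then $E+D=W_2^\perp$, and $F$ consists of the singular complements of $W_1^\perp$ that lie in $W_2^\perp$.

Let $R$ be the pointwise stabilizer of $W_2$ in $Q_{W_1}$. It preserves $F$ and acts freely on it. Any member of $F$ is $gE$ for some $g\in Q_{W_1}$. For $w\in W_2$, the vector $gw-w$ lies in $W_1$ and is perpendicular to $gE$, so it is zero. Thus $g\in R$. ∎

**Lemma 3.2.** *Let $G$ be a classical group.*

(a) *The set $X_1$ is covered by two patches of volume at most $|X_1|$. It is also covered by three translates of a single such patch.*

(b) *If $D$ is cosingular of codimension $L\le m-2$, then the singular points in $D$ are covered by two patches of volume at most $q^{-L}|X_1|$.*

*Proof.* The linear case follows from Lemma 2.2(c). Otherwise let $M$ be a maximal singular subspace, chosen in (b) to contain $D^\perp$. Every singular point of $M^\perp$ lies in $M$. So there is a projection
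$$\pi:X_1\setminus\mathbb P(M)\longrightarrow\mathbb P(V/M^\perp),$$
which is equivariant under $\mathrm{SL}(M)$. Its fibres all have the same size, and they are exact by Lemmas 3.1 and 2.2(b). By Lemma 2.2(a,c), the preimage of every nonempty projective subspace is exact. The set $\mathbb P(M)$ is exact as well. This proves the first statement of (a).

Choose mutually perpendicular hyperbolic pairs $(e_i,f_i)$ with $M=\langle e_1,\dots,e_m\rangle$. Replacing $e_i$ by $f_i$ for an even number of indices gives a $G$-translate of $M$. Two sets of even size cover $\{1,\dots,m\}$, so some three translates of $M$ have zero intersection. The corresponding three translates of $X_1\setminus\mathbb P(M)$ cover $X_1$.

For (b), use the exact sets $\pi^{-1}(\mathbb P(D/M^\perp))$ and $\mathbb P(M)$. The first has size at most
$$\frac{q^{m-L}-1}{q^m-1}|X_1|\le q^{-L}|X_1|.$$
The fibre of $\pi$ through $\langle v\rangle$ contains the $q^{m-1}$ points $\langle v+u\rangle$ with $u\in M\cap v^\perp$. Hence $|\mathbb P(M)|\le q^{1-m}|X_1|\le q^{-L}|X_1|$. ∎

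## 4. Proof of Theorem A

**Proposition 4.1.** *Every finite group $G\ne1$ can be written as $G=ZBH$, where $H$ is a proper subgroup, $B$ is a box of volume at most $[G:H]$, and $|Z|\le250$.*

*Proof.* Equivalently, we need a transitive $G$-set $X$ with $|X|>1$ that is covered by $250$ translates of one patch of volume at most $|X|$. This property lifts from quotients, so we may assume that $G$ is simple.

*Cyclic and alternating groups.* For a cyclic group use Lemma 2.2(b). For the alternating group of degree $n$, use two translates of the long orbit of an $n$-cycle or an $(n-1)$-cycle, whichever is even.

*Lie type, with $\mathcal W$ of rank at most $8$.* Every finite irreducible Coxeter group that occurs here has a proper parabolic subgroup $\mathcal W_J$ of index at most $240$. The extreme case is $E_7\subset E_8$. Since $U_w'wP_J\subseteq wU^-P_J$, formula (1) covers $G/P_J$ by at most $240$ translates of one $U^-$-orbit. That orbit is exact.

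*Lie type of larger rank.* These groups are classical, and Lemma 3.2(a) applies.

*The sporadic groups and the Tits group.* Here $N=|G|<10^{54}<e^{125}$. Take $H=1$ and use the doubling argument of Babai and Erdős [BE]. If $Y$ misses a proportion $\delta$ of $G$, then $Y\cup Yg$ misses a proportion $\delta^2$ on average over $g$. Choose $t$ with $N/2<2^t\le N$. Starting from $\{1\}$, we obtain a box $[2]_{a_1}\cdots[2]_{a_t}$ that misses a proportion at most $(1-1/N)^{2^t}<e^{-1/2}$. The expected number of elements missed by $250$ independent random left translates is less than $Ne^{-125}<1$. ∎

The loss in this proposition is paid only where a coset space has to be divided among several factors. It therefore does not accumulate along a subgroup chain.

*Proof of Theorem A.* If $x_i=1$, take $A_i=\{1\}$ and discard this index. Iterating Proposition 4.1 gives a chain $G=G_0>\dots>G_r=1$.

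Divide $[0,\log|G|]$ into consecutive intervals $I_1,\dots,I_r$ of lengths $\log[G_{t-1}:G_t]$. Divide it also into consecutive intervals $J_1,\dots,J_h$ of lengths $\log x_i$. Whenever $I_t\cap J_i$ has positive length, write that length as $\log y_{t,i}$.

Fix $t$, and let $a,\dots,b$ be the indices $i$ for which $y_{t,i}$ is defined. We choose sets with
$$G_{t-1}=C_{t,a}\cdots C_{t,b}\,G_t.$$
If $a=b$, take a transversal, which has size $y_{t,a}$. If $a<b$, Proposition 4.1 and Lemma 2.1 give such sets with $|C_{t,a}|\le250y_{t,a}$ and $|C_{t,i}|\le2y_{t,i}$ for $i>a$.

Let $A_i$ be the product of the sets $C_{t,i}$ in increasing order of $t$. Then $G=A_1\cdots A_h$. For a given $i$, the factor $250$ occurs only if the right endpoint of $J_i$ is interior to $I_t$. The factor $2$ occurs only if the left endpoint is. Each happens for at most one $t$, so $|A_i|\le500x_i$. ∎

## 5. Almost tiles of any prescribed size

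For Theorem B we must also remove the rounding loss in Lemma 2.1. This is already an issue for elementary abelian $2$-groups, where we cannot restrict attention to sets whose size is a power of $2$.

We use covering codes. The code below is a standard enlargement of the Hamming code (see [BL]). The idea of passing between alphabets of nearly equal size comes from work on asymptotically perfect coverings [KP].

**Lemma 5.1.** *There are functions $N(y)$ and $\delta(y)$ on the positive integers, with $\delta(y)\to0$, such that every finite group $\Gamma$ of order at least $N(y)$ is a product $AB$ with*
$$|A|\le(1+\delta(y))\,y,\qquad|B|\le(1+\delta(y))\,|\Gamma|/y.$$

*Proof.* We may assume that $y$ is large. All error terms below are uniform as $y\to\infty$. It suffices to find such a decomposition of some subgroup of $\Gamma$, since we can then multiply $B$ by a right transversal.

If $\Gamma$ has an element $a$ of order $M\ge y^2$, use $\langle a\rangle=[y]_a[\lceil M/y\rceil]_{a^y}$.

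Otherwise all element orders, and hence all primes dividing $|\Gamma|$, are less than $y^2$. By taking $N(y)$ large we can force some Sylow subgroup $P$ to be as large as we wish. A maximal abelian normal subgroup $P_0$ of $P$ is self-centralizing, so $|P|\le|P_0|\cdot|P_0|!$. Thus $P_0$ is large and has exponent less than $y^2$. It follows that $\Gamma$ contains an elementary abelian $p$-group whose rank is as large as we wish in terms of $y$.

*Case 1: $p\ge y^{1/8}$.* Put $a=\lfloor y^{1/9}\rfloor$. In $(\mathbb Z/p)^9$ take
$$A=\{0,1,\dots,a-1\}^9,\qquad B=\{0,a,\dots,(\lceil p/a\rceil-1)a\}^9.$$
These sets work because $a^9\sim y$ and $a/p\to0$.

*Case 2: $p<y^{1/8}$.* Choose a power $Q$ of $p$ with $y^{3/4}\le Q<y^{7/8}$. Let $\ell$ be the least prime with $\ell\ge y/Q$. Then $\ell\to\infty$. The prime number theorem gives $\ell Q\sim y$, and so $\ell^2/Q\to0$.

Let $E$ be elementary abelian of order $Q$. We work in the subgroup $E^{\ell+1}$. Let $A$ be the set of words with at most one nonzero coordinate, so that $|A|\le(\ell+1)Q\sim y$.

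Put $r=\lceil Q/\ell\rceil$ and $\Sigma=\mathbb F_\ell\times\mathbb Z/r$. Let $z_0,\dots,z_\ell$ span the $\ell+1$ lines through the origin in $\mathbb F_\ell^2$. Define
$$\mathcal C=\Big\{(u_i,v_i)_{i=0}^{\ell}\in\Sigma^{\ell+1}:\ \sum u_iz_i=0,\ \sum v_i=0\Big\}.$$
Every word can be moved into $\mathcal C$ by altering at most one coordinate. Indeed, correct the first equation by changing a suitable $u_i$, and correct the second by changing $v_i$ for the same $i$.

Fix any surjection of sets $\Sigma\to E$, and let $B$ be the coordinatewise image of $\mathcal C$. Then $A+B=E^{\ell+1}$, and
$$|B|\le\ell^{\ell-1}r^\ell\le\frac{(Q+\ell)^\ell}{\ell}\le e^{\ell^2/Q}\,\frac{Q^{\ell+1}}{\ell Q}=(1+o(1))\frac{|E^{\ell+1}|}{y}.\qquad∎$$

## 6. Reduction of Theorem B to simple groups

### Conventions

If Theorem B failed for some $h$ and $\varepsilon$, there would be a sequence of counterexamples with $\min x_i\to\infty$. From now on, therefore, groups, sets and numbers are sequences, with the index suppressed. The number of factors is always fixed.

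To avoid repeatedly passing to subsequences, we take all limits along a fixed nonprincipal ultrafilter. Assertions need only hold on a set of indices belonging to it. In any finite case distinction we may then assume that one case always holds.

Write $a\ll b$ if $a/b\to0$, and $a\asymp b$ if $a/b$ has a finite positive limit. For positive sequences, exactly one of $a\ll b$, $a\asymp b$, $b\ll a$ holds. Given finitely many sequences tending to infinity, there is a sequence $s\to\infty$ that is $\ll$ all of them.

A *shape* is a tuple $x=(x_1,\dots,x_h)$ with every $x_i\to\infty$. Put $c_j=x_1\cdots x_j$. We call $c_h$ the *total* of $x$, and $c_1,\dots,c_{h-1}$ its *cuts*.

A group $G$ *has shape* $x$ if $G=A_1\cdots A_h$ with $|A_i|\le(1+o(1))x_i$. It is *$h$-flexible* if it has every shape of total $|G|$ with at most $h$ entries. It is *flexible* if it is $h$-flexible for every $h$.

To prove Theorem B it suffices to show that all groups are flexible. All groups are trivially $1$-flexible.

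We use three rules.

**(R1)** If a subgroup $H\le G$ has shape $x$, then $G$ has the shape obtained by multiplying either the first or the last entry by $[G:H]$. This follows by using a left or right transversal.

**(R2)** Let $N\lhd G$. Suppose that $G/N$ has shape $(u_1,\dots,u_j,s)$ and that $N$ has shape $(v_1,\dots,v_k)$, with $k\ge2$. Then $G$ has shape
$$(u_1,\dots,u_{j-1},\ u_jv_1,\ v_2,\dots,v_{k-1},\ v_ks).$$
To see this, lift the factors of $G/N$ to sets $A_1,\dots,A_j,S$ of the same sizes, and write $G=A_1\cdots A_jNS$. The rule also holds with the entry $s$ omitted, and then $k=1$ is allowed.

**(R3)** If $|\Gamma|\to\infty$, there is $t\to\infty$ such that $\Gamma$ has shape $(y,|\Gamma|/y)$ whenever $y\to\infty$ and $y\le t$. For this, take $N(y)$ in Lemma 5.1 increasing and at least $y^2$. Let $t$ be the largest integer with $N(t)\le|\Gamma|$, and apply the lemma to $\lfloor y\rfloor$.

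### The reduction

The main difficulty arises when a cut lies within a bounded factor of the index of a term of a composition series. We handle it by moving a slowly growing piece of the group to the far right, which shifts all the cuts.

**Proposition 6.1.** *Let $h\ge2$, and let $\mathfrak C$ be either the class of finite solvable groups or the class of all finite groups. Suppose that all groups in $\mathfrak C$ are $(h-1)$-flexible, and that all simple groups in $\mathfrak C$ are $h$-flexible. Then all groups in $\mathfrak C$ are $h$-flexible.*

*Proof.* Let $G\in\mathfrak C$, and let $x=(x_1,\dots,x_h)$ be a shape of total $|G|$.

**Step 1.** *If $G$ has a simple quotient $G/N$ of order $M\gg x_1$, then $G$ has shape $x$.*

Let $j$ be least with $M=O(c_j)$. Then $j\ge2$ and $c_{j-1}\ll M$.

If $j=h$, then $G/N$ has shape $(x_1,\dots,x_{h-1},M/c_{h-1})$. Lift the factors and multiply the last one by $N$.

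If $j<h$, choose $s\to\infty$ with $s\ll M/c_{j-1}$ and $s\ll x_h$. Put $u=M/(sc_{j-1})$. Both $u$ and $x_j/u=sc_j/M$ tend to infinity. The simple group $G/N$ has shape $(x_1,\dots,x_{j-1},u,s)$, which has at most $h$ entries. The group $N$ has shape
$$(x_j/u,\ x_{j+1},\dots,x_{h-1},\ x_h/s),$$
which has at most $h-1$ entries. Apply (R2).

**Step 2.** Fix a composition series of $G$. Let $G_i$ be its last term of index at most $x_1$. If
$$[G:G_i]\ll x_1\ll[G:G_{i+1}],$$
apply Step 1 to $G_i$, with first entry $x_1/[G:G_i]$, and then use (R1).

Otherwise some term $K$ of the series satisfies $\gamma:=x_1/[G:K]\asymp1$. For $1\ll y\ll x_h$, define the shape
$$x(y)=(y,\ x_2,\dots,x_{h-1},\ \gamma x_h/y).$$
Its total is $|K|$.

**Step 3.** *There is $t\to\infty$, with $t\ll x_1$ and $t\ll x_h$, such that $K$ has shape $x(y)$ whenever $y\to\infty$ and $y=O(t)$.*

Put $z=\min_i x_i^{1/3}$. Let $K_1$ be the smallest term of the series with $K_1\le K$ and $[K:K_1]!\le z$. Since $|K|\gg z$, we have $K_1\ne1$.

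Suppose first that $[K:K_1]\to\infty$. Let $N$ be the core of $K_1$ in $K$. Then $[K:N]\to\infty$ and $[K:N]\le z$. By (R3), we can choose $t\to\infty$ with $t\ll z$ so that $K/N$ has shape $(y,[K:N]/y)$ for all the stated $y$. Divide the second entry of $x(y)$ by $[K:N]/y$ and delete the first entry. The result is a shape of total $|N|$ with $h-1$ entries, so $N$ has this shape. Apply (R2).

Suppose instead that $[K:K_1]$ is bounded. Then the next composition factor $K_1/K_2$ has order tending to infinity. Choose $t\to\infty$ with $t\ll z$ and $t\ll|K_1/K_2|$. Step 1 applies to $K_1$ and the shape $x(y)$ with its last entry divided by $[K:K_1]$. Now use (R1).

**Step 4.** *There are $s\to\infty$ with $s=O(t)$, and sets $Y,Y'$, such that*
$$G=YKY',\qquad|Y|\le(1+o(1))[G:K]/s,\qquad|Y'|\le(1+o(1))s.$$

Let $H$ be the largest term of the series with $H\ge K$ and $[H:K]\le t$. Since $t\ll[G:K]$, we have $H\ne G$. If $[H:K]\to\infty$, take $s=[H:K]$ and use transversals.

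Otherwise let $H^+$ be the term preceding $H$. The simple group $H^+/H$ has order $M\to\infty$. Choose $s_0\to\infty$ with $s_0\le t$ and $s_0\ll M$. This simple group has shape $(M/s_0,s_0)$. Lifting its factors gives $H^+=Y_0HY_0'$ with
$$|Y_0|\le(1+o(1))M/s_0,\qquad|Y_0'|\le(1+o(1))s_0.$$
Take $s=s_0[H:K]$, and use a left transversal of $H^+$ in $G$ and a right transversal of $K$ in $H$.

**Conclusion.** By Step 3, $K$ has shape $x(\gamma s)$. Multiply its first factor on the left by $Y$, and its last factor on the right by $Y'$. This shows that $G$ has shape $x$. ∎

**Corollary 6.2.** *Solvable groups are flexible.*

*Proof.* A cyclic group $\langle a\rangle$ of order $x_1\cdots x_h$ equals
$$[n_1]_a\,[n_2]_{a^{n_1}}\cdots[n_h]_{a^{n_1\cdots n_{h-1}}},\qquad n_i=\lceil x_i\rceil.$$
So cyclic groups are flexible. Apply Proposition 6.1 and induction on $h$. ∎

## 7. Simple groups

Let $X$ be a transitive $G$-set with a base point $\xi$. Say that $X$ *has shape* $y=(y_1,\dots,y_j)$ if $X=A_1\cdots A_j\xi$ with $|A_i|\le(1+o(1))y_i$. This does not depend on $\xi$.

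Call a subset of $X$ *negligible* if it is covered by a bounded number of patches of volume $o(|X|)$.

**Lemma 7.1.** *Let $y$ be a shape of total $|X|$, and let $Y\subseteq X$ have negligible complement. Then $X$ has shape $y$ in each of the following cases.*

(a) *$Y\subseteq A_1\cdots A_j\xi$ with $|A_i|\le(1+o(1))y_i$.*

(b) *$Y=ZR\xi$, where $R$ is a solvable subgroup, $|Z|\ll y_1$ and $|Z||R|\le|X|$.*

*Proof.* (a) Consider a patch $Bg\xi$ of volume $\delta|X|$, with $\delta\to0$. Apply Lemma 2.1 to $B$ and the numbers $\max(1,\delta^{1/j}y_i)$, and absorb $g$ into the last factor. The patch then lies in $B_1\cdots B_j\xi$ with $|B_i|=o(y_i)$. Replace each $A_i$ by $A_i\cup B_i$, and repeat for each of the boundedly many patches.

(b) Since $|Y|\sim|X|$, we have $|Z||R|\sim|X|$. By Corollary 6.2, $R$ has shape $(y_1/|Z|,y_2,\dots,y_j)$. Absorb $Z$ into the first factor and apply (a). ∎

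### Bounded rank

**Lemma 7.2.** *Simple groups of Lie type and classical groups are flexible if their rank is bounded.*

*Proof.* Let $x=(x_1,\dots,x_h)$ be a shape of total $|G|$. The field size tends to infinity. Hence $|T|\to\infty$, $|U|\to\infty$, and $|U_w'|\to\infty$ for $w\ne1$.

Let $G$ act on itself by left multiplication. By Lemma 2.2(b), the set
$$U_wwTU^-=U_w\,(wTU^-w^{-1})\,w$$
is a patch of volume $|U_w||T||U|\le|G|/|U_w'|$. So by (1) the complement of $UTU^-$ is negligible. In particular $|U|^2|T|\sim|G|$. We rescale $x_h$ by a factor $1+o(1)$ so that $x$ has total $|U|^2|T|$.

Choose $s\to\infty$ with $s\ll|T|$ and $s\ll x_1$, such that neither $s|U|$ nor $s|U|^2$ is $\asymp$ a cut of $x$. To see that this is possible, take $t\to\infty$ with $t^{2h}\ll\min(|T|,x_1)$. Each of the $2(h-1)$ forbidden relations excludes at most one of the candidates $t,t^2,\dots,t^{2h}$.

Merging the cuts of $x$ with those of $(s,|U|,|U|,|T|/s)$ now gives a shape that refines both. Write it as $(s,\mathbf u,\mathbf v,\mathbf w)$, where the tuples $\mathbf u,\mathbf v,\mathbf w$ have totals $|U|,|U|,|T|/s$.

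By Corollary 6.2, the groups $U$, $U^-$ and $T$ have shapes $\mathbf u$, $\mathbf v$ and $(s,\mathbf w)$ respectively. Let $T=T_0T_1\cdots T_r$ be the last of these decompositions. Since $T$ normalizes both $U$ and $U^-$,
$$UTU^-=T_0\,U\,U^-\,T_1\cdots T_r.$$
Insert the decompositions of $U$ and $U^-$, and group consecutive factors according to $x$. Lemma 7.1(a) finishes the proof. ∎

### Unbounded rank

For an alternating group of degree $n$, let $X_k$ be the set of ordered $k$-tuples of distinct points. For a classical group, $X_k$ still denotes the set of singular $k$-subspaces.

**Lemma 7.3.** *Fix $k$. Let $G$ be alternating or classical, with $n\to\infty$. Then $X_k$ has every shape $y$ of total $|X_k|$.*

*Proof for alternating groups.* Choose an odd integer $L\to\infty$ with $L^k\ll y_1$ and $L\ll n$. Let $b$ be the largest odd integer with $Lb\le n-2$. Identify $Lb$ of the points with $\mathbb Z/Lb$, and call the residue classes modulo $L$ *blocks*. Call the other points *spare*. There are at least two spare points and at most $O(L)$.

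Let $R\cong(\mathbb Z/b)^k$ be generated by $b$-cycles on $k$ chosen blocks. Let $\xi$ be a tuple with one entry in each of these blocks. For each ordered list of $k$ distinct blocks, choose an even permutation that sends the chosen blocks to that list. The parity can be corrected on the spare points.

These permutations form a set $Z$ with $|Z|\le L^k\ll y_1$. The set $ZR\xi$ consists of the tuples with entries in $k$ different blocks, and it has exactly $|Z||R|$ elements. By Lemma 7.1(b), it remains to show that the other tuples are negligible.

Any nonempty set $S$ of points is an orbit of a cycle of odd length supported on $S$, or is such an orbit together with one more point. So the extensions of a partial tuple by one new entry from a set $S$ of unused points are covered by two patches of volume at most $|S|$. We apply Lemma 2.2(a) one entry at a time.

* The tuples with a spare point in a specified position are covered by $2^k$ patches of volume $O(Ln^{k-1})$.
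* Let $\sigma$ be the even permutation $i\mapsto i+1$ of $\mathbb Z/Lb$. The pairs of distinct points in a common block form the set $[Lb]_\sigma\{(0,iL):0<i<b\}$. So the tuples with two specified entries in a common block are covered by $2^k$ patches of volume at most $Lb^2n^{k-2}\le n^k/L$.

All these volumes are $o(|X_k|)$, and there are boundedly many choices of positions.

*Proof for classical groups.* If $q$ is bounded, choose an integer $L\to\infty$ with $L\le m-2$ and $q^{kL}\ll y_1$. If $q\to\infty$, take $L=k^2+1$. In both cases $q^{k^2-L}\to0$. Fix a cosingular subspace $D$ of codimension $L$.

We first show that the set of $E\in X_k$ with $E\cap D\ne0$ is negligible. Let $\Phi$ be the set of flags $E_1<\dots<E_k$ of singular subspaces with $\dim E_i=i$. Then $|\Phi|\le q^{k^2}|X_k|$.

The extensions of a flag of length $i$ by one step correspond to the singular points of $E_i^\perp/E_i$, or of $V/E_i$ in the linear case. The stabilizer of the flag induces at least the corresponding classical group on this space. Use Lemma 3.2(b) for $E_1$, Lemma 3.2(a) for each later step, and Lemma 2.2(a) to combine them. We find that the flags with $E_1\subseteq D$ are covered by $2^k$ patches of volume at most
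$$q^{-L}|\Phi|\le q^{k^2-L}|X_k|=o(|X_k|).$$
Projecting these patches to $X_k$ proves the claim.

Now let $Y=\{E\in X_k:E\cap D=0\}$. It maps onto the Grassmannian $\mathrm{Gr}$ of $k$-subspaces of $V/D$, equivariantly under the stabilizer of $D$. That stabilizer induces at least $\mathrm{SL}(V/D)$. By Lemma 3.1, each fibre is a regular orbit of a $p$-group.

If $q$ is bounded, it follows that $Y=ZR\xi$, where $R$ is a $p$-group,
$$|Z|=|\mathrm{Gr}|\le q^{kL}\ll y_1,\qquad|Z||R|=|Y|.$$
Lemma 7.1(b) applies.

If $q\to\infty$, choose a cosingular subspace $D_1\supseteq D$ of codimension $k$. The members of $\mathrm{Gr}$ that meet $D_1/D$ nontrivially form the complement of the big Schubert cell. This complement is a union of fewer than $\binom Lk$ Schubert cells. Each is an orbit of a $p$-subgroup of $\mathrm{SL}(V/D)$ and has size at most $|\mathrm{Gr}|/q$. By Lemma 2.2(a,b), the preimage of each in $Y$ is a patch of volume at most $|X_k|/q$.

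Hence the set of singular complements of $D_1$ has negligible complement in $X_k$. By Lemma 3.1 it is a regular orbit of a $p$-group. Apply Lemma 7.1(b) with $Z=\{1\}$. ∎

**Proposition 7.4.** *Let $h\ge2$. If all finite groups are $(h-1)$-flexible, then all finite simple groups are $h$-flexible.*

*Proof.* Let $G$ be simple, and let $x=(x_1,\dots,x_h)$ be a shape of total $|G|$. By the classification, Corollary 6.2 and Lemma 7.2, we may assume that $G$ is alternating or classical with $n\to\infty$. We treat all such groups, including the classical groups with nontrivial centre.

Put $\lambda(G)=n$ in the alternating case and $\lambda(G)=q^n$ in the classical case. For fixed $k$, the size of $X_k$ is $(1+o(1))n^k$ in the first case and $q^{kn+O(1)}$ in the second. Thus
$$|X_k|=\lambda(G)^{k+o(1)},\qquad|X_k|\ll|G|.$$

*Case 1: $x_1\le\lambda(G)^3$.* Each cut is $\asymp|X_k|$ for at most one $k$. So there is $k\in\{4,\dots,h+3\}$ such that $|X_k|$ is not $\asymp$ any cut. Since $x_1\ll|X_k|\ll|G|$, there is $j$ with $2\le j\le h$ and
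$$c_{j-1}\ll|X_k|\ll c_j.$$
By Lemma 7.3, $X_k$ has shape $(x_1,\dots,x_{j-1},|X_k|/c_{j-1})$. Equivalently, $G=A_1\cdots A_jH$ with factors of these sizes up to $1+o(1)$, where $H$ is a point stabilizer.

The group $H$ has shape $(c_j/|X_k|,x_{j+1},\dots,x_h)$, because this shape has at most $h-1$ entries. Merging $A_j$ with the first factor of $H$ shows that $G$ has shape $x$.

*Case 2: $x_1>\lambda(G)^3$.* Take the standard chain $G=G_0>G_1>\dots>G_r$ of groups of the same type. In the alternating case, fix one more point at each step, and stop at degree $5$. In the linear case, lower the dimension by one at each step. In the other classical cases, fix one more hyperbolic pair at each step. In all classical cases, take images in $G$ and stop at $m=5$. Then
$$[G_i:G_{i+1}]\le\lambda(G_i)^2.$$

Let $i$ be largest with $[G:G_i]\lambda(G_i)\le x_1$, and put $x_1'=x_1/[G:G_i]$. Since $|G_i|\ge x_2\to\infty$, we have $x_1'\ge\lambda(G_i)\to\infty$. So $(x_1',x_2,\dots,x_h)$ is a shape of total $|G_i|$. By (R1) it suffices to show that $G_i$ has this shape.

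If the degree or dimension of $G_i$ is bounded, then $G_i$ is classical, because its order tends to infinity. Lemma 7.2 then applies. Otherwise $i<r$, and the maximality of $i$ gives
$$x_1'<[G_i:G_{i+1}]\,\lambda(G_{i+1})\le\lambda(G_i)^3.$$
So Case 1 applies to $G_i$. ∎

*Proof of Theorem B.* All finite groups are $1$-flexible. If all are $(h-1)$-flexible, then all simple groups are $h$-flexible by Proposition 7.4. Proposition 6.1 then shows that all finite groups are $h$-flexible. By induction all finite groups are flexible, so no sequence of counterexamples to Theorem B exists. ∎
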